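\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\calo}{\mathcal O}
\newcommand{\calp}{\mathcal P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pois}{Pois}

\begin{document}

\title[Relaxed $\calo$-operators and Poisson structures]{Relaxed $\calo$-operators, Yang-Baxter equations and the Poisson structures on Grassmannians and flag varieties}
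\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We relax the identity of an extended $\calo$-operator and show that the resulting constant equation is equivalent to the classical Yang-Baxter equation with spectral parameter. We deduce that the holomorphic Poisson structures on the Grassmannian $\Gr(m,n)$, $3\le m\le n-3$, are exactly the constant terms of the elliptic, trigonometric and rational $r$-matrices. The same holds for all irreducible compact Hermitian symmetric spaces except projective spaces, quadrics and $\Gr(2,n)$. On a flag variety of a simple group with Picard rank at least three, the Poisson structures correspond to the Lie bialgebra structures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two classification problems of separate origin meet in this paper. The first concerns the operators that solve Yang-Baxter equations. Building on work of Semenov-Tian-Shansky~\cite{Se} and Aguiar~\cite{Ag}, Bai, Guo and Ni~\cite{BGN1,BGN2} collected these operators under the notion of an extended $\calo$-operator, which is still being carried over to other kinds of algebras~\cite{LL}. On a finite-dimensional algebra such operators describe constant solutions. The main solutions used in integrable systems depend on a spectral parameter. Belavin and Drinfeld~\cite{BD1} divided them into elliptic, trigonometric and rational ones.

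The second problem is to find all holomorphic Poisson structures on a given Fano manifold. It has been solved for $\mathbb P^3$ and the other Fano threefolds of Picard rank one~\cite{CL,LPT,Py}. To our knowledge it has not been solved for any Fano manifold of Picard rank one and larger dimension. For Grassmannians, the spaces of polyvector fields are known~\cite{BS}. Examples of Poisson structures come from Lie bialgebras~\cite{GY} and from bundles on elliptic curves~\cite{FO,HP}.

We show that, for most Grassmannians and flag varieties, the two problems are the same. The link is an operator identity whose modification term is no longer required to be invariant.

\smallskip
{\bf Notations: } The base field is $\CC$. Except in Section~\ref{ss:aybe}, $\g$ is a simple Lie algebra with Killing form $(\,,\,)$ and highest root $\theta$, and $G$ is its simply connected group. We write $\Omega=\sum I_a\ot I_a$ for an orthonormal basis $\{I_a\}$, and $\br:\g\ot\g\to\g$ for the bracket. Elements of $\Lambda^p\g$ are regarded both as alternating tensors and as alternating forms on $\g$.

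\subsection{Extended $\calo$-operators and Yang-Baxter equations}

Put
$$\CYB(r)=[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}].$$
We identify $r\in\Lambda^2\g$ with the skew-adjoint operator $\alpha$ given by $(\alpha u,v)=r(u,v)$. The {\bf generalized classical Yang-Baxter equation (GCYBE)} asks that $\CYB(r)$ be $\g$-invariant. Its solutions are the Lie bialgebra structures on $\g$. Its operator form is
\begin{equation}
[\alpha u,\alpha v]-\alpha([\alpha u,v]+[u,\alpha v])=\kappa[u,v],\quad\forall u,v\in\g,
\label{eq:ext}
\end{equation}
for some $\kappa\in\CC$. In the language of~\cite{BGN1,BGN2}, $\alpha$ is an extended $\calo$-operator of mass $\kappa$. The modification of an extended $\calo$-operator must be a module homomorphism, so on $\g$ it is a scalar.

\begin{defn}
A {\bf spectral solution} is a germ of a meromorphic $\g\ot\g$-valued function
$$r(z)=\frac{\Omega}{z}+r_0+r_1z+\cdots$$
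such that $r_{21}(-z)=-r(z)$ and $\CYB(r)=0$, where $r_{ij}$ is evaluated at $x_i-x_j$. We call $r_0\in\Lambda^2\g$ its {\bf constant term}. We call $r_0$, its operator and $r(z)$ {\bf normalized} if $\br(r_0)=0$.
\end{defn}

Every spectral solution is gauge equivalent to a normalized one (Remark~\ref{rk:norm}).

\subsection{Relaxed $\calo$-operators and Poisson structures}

\begin{defn}
A skew-adjoint operator $\alpha$ on $\g$ is a {\bf relaxed $\calo$-operator} if there is a linear map $\beta:\g\to\g$, with adjoint $\beta^*$, such that for all $u,v\in\g$
\begin{equation}
[\alpha u,\alpha v]-\alpha([\alpha u,v]+[u,\alpha v])=\beta[u,v]+[\beta^*u,v]+[u,\beta^*v].
\label{eq:rel}
\end{equation}
\end{defn}

For $\beta=\kappa/3$ this is Eq.~(\ref{eq:ext}). Our first theorem says that this constant identity contains the whole Yang-Baxter equation with spectral parameter.

\begin{theorem}\label{thm:A}
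Suppose that $\g$ is not of type $A_1$, $A_2$ or $B_2$. Taking the constant term is a bijection from the normalized spectral solutions to the normalized relaxed $\calo$-operators.
\end{theorem}

Theorem~\ref{thm:aybe} is a counterpart for the associative Yang-Baxter equation of~\cite{BGN1}.

Let $X=G/P$ with $P$ parabolic. The action of $G$ gives maps $\pi=\pi_p:\Lambda^p\g\to H^0(X,\Lambda^pT_X)$. Let $\Pois(X)\subseteq H^0(X,\Lambda^2T_X)$ be the variety of all holomorphic Poisson structures on $X$. No compatibility with the action of $G$ is assumed. Our main result is the following.

\begin{theorem}\label{thm:B}
\begin{enumerate}
\item Let $X$ be a Grassmannian $\Gr(m,n)$ with $3\le m\le n-3$, a Lagrangian Grassmannian of type $C_n$ with $n\ge3$, a spinor variety of type $D_n$ with $n\ge5$, or the Hermitian symmetric space of type $E_6$ or $E_7$. Then $r(z)\mapsto\pi(r_0)$ is a bijection from the normalized spectral solutions to $\Pois(X)$.
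\item Let $X$ have Picard rank at least three, or let $X$ be a variety of flags $0\subset V_1\subset V_2\subset\CC^n$ whose three successive quotients have dimensions between $1$ and $n-3$. Then $r\mapsto\pi(r)$ is a bijection from the solutions of the GCYBE to $\Pois(X)$.
\end{enumerate}
\end{theorem}

In particular, the theorem covers every variety of flags in $\CC^n$ whose successive quotients have dimension at most $n-3$. For the complete flag variety $\mathrm{Fl}_n$ and $3\le m\le n-3$, it gives a commutative diagram
$$
\begin{array}{ccc}
\{\text{solutions of the GCYBE}\}&\overset{\sim}{\longrightarrow}&\Pois(\mathrm{Fl}_n)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\{\text{normalized relaxed $\calo$-operators}\}&\overset{\sim}{\longrightarrow}&\Pois(\Gr(m,n)).
\end{array}
$$
The left arrow subtracts an inner derivation, and the right arrow is the direct image.

The Belavin-Drinfeld classification thus becomes a classification of Poisson structures (Corollary~\ref{co:tri}). The variety $\Pois(\Gr(m,n))$ is independent of $m$ in the stated range. It has one elliptic irreducible component, of dimension $n^2+1$, for each primitive $n$-th root of unity (Theorem~\ref{thm:ell}).

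The result has two limits. First, the rational solutions, like the constant solutions with $\kappa=0$, are described by subalgebras with $2$-cocycles~\cite{St} and not by a list. Second, we make no claim for the remaining varieties of Picard rank one or two, which include projective spaces, quadrics and $\Gr(2,n)$.

It is well known that Yang-Baxter equations produce Poisson structures. What is new in Theorem~\ref{thm:B} is that every Poisson structure arises in this way, and from a unique solution. The proof combines Drinfeld's twisting equation~\cite{Dr} with theorems of Garland and Lepowsky~\cite{GL}, Kostant~\cite{Ko1,Ko2} and Bott~\cite{Bo}.

\subsection{Layout of the paper}

Section~\ref{sec:coh} interprets relaxed $\calo$-operators in the cohomology of a current algebra. Section~\ref{sec:spec} proves Theorem~\ref{thm:A} and its associative counterpart. The two parts of Theorem~\ref{thm:B} are proved in Sections~\ref{sec:herm} and~\ref{sec:flag}.

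\section{Relaxed $\calo$-operators and current algebra cohomology}\label{sec:coh}

We set up a complex in Section~\ref{ss:cx} and describe its cohomology in low degrees in Section~\ref{ss:gl}. In Section~\ref{ss:op} we use it to restate Eq.~(\ref{eq:rel}).

\subsection{The Yang-Baxter complex}\label{ss:cx}

This subsection uses only that the form on $\g$ is symmetric, invariant and nondegenerate.

We attach a variable $x_i$ to the $i$-th tensor factor, so that subscripts refer both to factors and to variables. A $\g^{\ot p}$-valued series is {\bf alternating} if it changes sign when two factors are exchanged together with their variables. Let $C^p$ be the space of alternating elements of $\g^{\ot p}[[x_1,\dots,x_p]]$, and let $C^p_d$ be its homogeneous part of degree $d$. Thus $C^p_0=\Lambda^p\g$.

Let $q(x,y)$ and $\Phi(x_1,\dots,x_p)$ be alternating, possibly with poles along the diagonals. Define
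$$\{q,\Phi\}=\sum_{i=0}^p(-1)^i\,[H_i,\Phi_{0\dots\hat\imath\dots p}],\qquad H_i=\sum_{j\ne i}q_{ij}.$$

\begin{lemma}\label{le:bianchi}
For alternating $q(x,y)$ and $s(x,y)$, the tensor $\CYB(q)$ is alternating, and
$$\CYB(q+s)=\CYB(q)+\{q,s\}+\CYB(s),\qquad \{q,\CYB(q)\}=0.$$
\end{lemma}

\begin{proof}
The first two claims follow by expansion from $q_{ji}=-q_{ij}$ and $s_{ji}=-s_{ij}$. For the last, put $\Phi=\CYB(q)$ and use the indices $0,1,2,3$. We have $H_0+H_1+H_2=-H_3$ and $[H_i,H_j]=\sum_{k\ne i,j}\Phi_{ijk}$. The Jacobi identity for $H_0,H_1,H_2$ therefore reads
\[[H_0,\Phi_{123}]-[H_1,\Phi_{023}]+[H_2,\Phi_{013}]-[H_3,\Phi_{012}]=0.\qedhere\]
\end{proof}

Let $\gamma=\Omega/(x-y)$ be Yang's solution of $\CYB(\gamma)=0$, and put $\delta=\{\gamma,\cdot\}$. Then
\begin{equation}
\CYB(\gamma+s)=\delta s+\CYB(s),\quad\forall s\in C^2.
\label{eq:mc}
\end{equation}
Let $\fn=t\g[t]$, and call the degree in $t$ the {\bf weight}. Pair $ux^i$ with $vt^j$ to $(u,v)$ if $j=i+1$, and to $0$ otherwise. This identifies $C^p_d$ with the space of $p$-cochains of $\fn$ of weight $p+d$.

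\begin{lemma}\label{le:ce}
The operator $\delta$ maps $C^p_d$ to $C^{p+1}_{d-1}$. Up to sign it is the Chevalley-Eilenberg differential of $\fn$.
\end{lemma}

\begin{proof}
For $h\in\g$, the invariance of $\Omega$ gives
\begin{equation}
\delta(hx^k)=[\Omega,h\ot1]\,\frac{x^k-y^k}{x-y}.
\label{eq:d1}
\end{equation}
The tensor $[\Omega,h\ot1]$ is the form $(u,v)\mapsto(h,[u,v])$. Hence on $C^1$ the operator $\delta$ is dual to the bracket of $\fn$. In general, collecting the terms that contain $\gamma_{ij}$ gives
$$\delta\Phi=\sum_{i<j}(-1)^{i+j-1}[\gamma_{ij},\Phi_{iK}+\Phi_{jK}],$$
where $K$ lists the indices other than $i,j$ in increasing order. By the case $p=1$, this is the Chevalley-Eilenberg formula up to sign.
\end{proof}

\subsection{Cohomology in low degrees}\label{ss:gl}

The hyperplanes $\{\varphi=k\}$, with $\varphi$ a positive root and $k\in\mathbb Z$, cut the real Cartan subalgebra into alcoves. For an alcove $D$ in the dominant chamber, let $N(D)$ be the set of pairs $(\varphi,k)$ with $k\ge1$ and $\varphi>k$ on $D$. Let $e_\varphi$ be a root vector. We use the following theorem; see~\cite{Ko2} for the formulation by alcoves.

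\begin{theorem}[Garland and Lepowsky \cite{GL}]\label{thm:gl}
The homology $H_p(\fn)$ is a direct sum of irreducible $\g$-modules, indexed by the dominant alcoves $D$ with $|N(D)|=p$. The summand of $D$ is generated by the class of the cycle $\bigwedge_{(\varphi,k)\in N(D)}e_\varphi t^k$.
\end{theorem}

Put $J^p=\delta C^{p-1}_1\subseteq\Lambda^p\g$. The next lemma is essentially due to Kostant~\cite{Ko1,Ko2}.

\begin{lemma}\label{le:coh}
\begin{enumerate}
\item If $\g$ is not of type $A_1$, $A_2$ or $B_2$, then the complex $(C,\delta)$ is exact at $C^2_d$ and at $C^3_d$ for all $d\ge1$.
\item The orthogonal complement of $J^p$ in $\Lambda^p\g$ is generated as a $\g$-module by products $e_{\varphi_1}\wedge\dots\wedge e_{\varphi_p}$, in which each $\varphi_i$ is a positive root of height greater than $\mathrm{ht}(\theta)-p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that the summand of $D$ has weight greater than $|N(D)|$. Then some root exceeds $2$ on $D$, and hence so does $\theta$. Thus $N(D)$ contains $(\theta,1)$ and $(\theta,2)$. For each pair $\{\varphi,\varphi'\}$ of positive roots with sum $\theta$, it also contains $(\varphi,1)$ or $(\varphi',1)$. There are $h^\vee-2$ such pairs, where $h^\vee$ is the dual Coxeter number. Therefore $|N(D)|\ge h^\vee$, and $h^\vee\ge4$ outside the three excluded types. So $H^p(\fn)$ is concentrated in weight $p$ for $p\le3$.

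(ii) The complement is the space of $p$-cycles of weight $p$. There are no $(p+1)$-chains of weight $p$, so it is the weight $p$ part of $H_p(\fn)$. For an alcove contributing to this part, $N(D)$ consists of $p$ pairs $(\varphi,1)$. The roots that occur form an upper set in the root poset. Each positive root is joined to $\theta$ by a chain of roots whose height increases by one at each step. This gives the bound.
\end{proof}

\subsection{The operator form}\label{ss:op}

By Eq.~(\ref{eq:d1}), $J^2$ consists of the tensors $[\Omega,h\ot1]$. Their operators are the inner derivations. Since the Casimir element acts on $\g$ as the identity,
\begin{equation}
\br[\Omega,h\ot1]=-h,\quad\forall h\in\g.
\label{eq:cas}
\end{equation}
So the normalized elements form a complement to $J^2$ in $\Lambda^2\g$.

\begin{prop}\label{pp:op}
An element $r\in\Lambda^2\g$ is a relaxed $\calo$-operator if and only if $\CYB(r)\in J^3$.
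\end{prop}

\begin{proof}
Pairing with $u\ot v\ot w$, and summing over cyclic permutations of $u,v,w$, we find
\begin{equation}
\CYB(r)(u,v,w)=\sum_{\rm cyc}([\alpha u,\alpha v],w).
\label{eq:cyb}
\end{equation}
As $\alpha$ is skew-adjoint, this is the left side of Eq.~(\ref{eq:rel}) paired with $w$. A $2$-cochain of weight $3$ has the form $(ut^2,vt)\mapsto(\beta u,v)$ with $\beta$ arbitrary. By Lemma~\ref{le:ce}, $J^3$ therefore consists of the forms
\begin{equation}
\psi_\beta(u,v,w)=\sum_{\rm cyc}(\beta[u,v],w).
\label{eq:psi}
\end{equation}
This is the right side of Eq.~(\ref{eq:rel}) paired with $w$.
\end{proof}

\section{Relaxed $\calo$-operators and spectral parameters}\label{sec:spec}

We first treat the classical Yang-Baxter equation. The associative equation is then handled by tensoring with a matrix algebra.

\subsection{The classical Yang-Baxter equation}

Here $\g$ is not of type $A_1$, $A_2$ or $B_2$.

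\begin{prop}\label{pp:formal}
Let $r_0$ be a normalized relaxed $\calo$-operator. There is a unique $s\in C^2$ with
$$s(0,0)=r_0,\qquad \br s(x,x)=0,\qquad \CYB(\gamma+s)=0.$$
Its coefficients are polynomial functions of $r_0$.
\end{prop}

\begin{proof}
Let $N_d=\{s\in C^2_d:\br s(x,x)=0\}$. By Eqs.~(\ref{eq:d1}) and (\ref{eq:cas}), we have $\br\,\delta(hx^{d+1})(x,x)=-(d+1)hx^d$. Hence $C^2_d=N_d\oplus\delta C^1_{d+1}$. By Lemma~\ref{le:coh}(i), the map $\delta:N_d\to\delta C^2_d$ is bijective for $d\ge1$.

We seek $s=\sum s_d$ with $s_d\in N_d$ and $s_0=r_0$. By Eq.~(\ref{eq:mc}), the equations to be solved are
\begin{equation}
\delta s_{d+1}=-\Phi_d,\quad d\ge0,
\label{eq:step}
\end{equation}
where $\Phi_d$ is the degree $d$ part of $\CYB(s_0+\dots+s_d)$. This gives uniqueness and polynomial dependence.

For existence we must show that $\Phi_d\in\delta C^2_{d+1}$. For $d=0$ this is Proposition~\ref{pp:op}. Let $d\ge1$, suppose that Eq.~(\ref{eq:step}) holds in lower degrees, and put $q=\gamma+s_0+\dots+s_d$. Then $\CYB(q)$ is $\Phi_d$ plus terms of higher degree. The degree $d-1$ part of the identity $\{q,\CYB(q)\}=0$ is $\delta\Phi_d=0$. By Lemma~\ref{le:coh}(i), $\Phi_d$ is a coboundary.
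\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $r(z)$ be a spectral solution, and write $r(x-y)=\gamma+s$. The degree zero part of Eq.~(\ref{eq:mc}) gives $\CYB(r_0)\in J^3$, so $r_0$ is relaxed. Since $s(x,x)=r_0$, Proposition~\ref{pp:formal} shows that a normalized $r(z)$ is determined by $r_0$.

Conversely, let $r_0$ be normalized and relaxed, and let $q=\gamma+s$ be given by Proposition~\ref{pp:formal}. We must show that $q$ depends only on $x-y$ and that it converges. For the first point we use a computation of Belavin and Drinfeld~\cite{BD2}.

The tensor $\Omega_{12}$ commutes with $q_{13}+q_{23}$ when $x_1=x_2$. So the restriction of $\CYB(q)=0$ to $x_1=x_2=x$, $x_3=y$ is
$$[\Omega_{12},\partial_xq_{13}]+[s_{12}(x,x),q_{13}+q_{23}]+[q_{13},q_{23}]=0.$$
Apply $\br$ to the first two factors. Let $Q$ be the symmetric bilinear map $Q(a\ot b,a'\ot b')=[a,a']\ot[b,b']$. By Eq.~(\ref{eq:cas}) and the equivariance of $\br$, we obtain
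\begin{equation}
\partial_xq=Q(q,q)+[\br s(x,x)\ot1,q].
\label{eq:ode}
\end{equation}
The last term is zero. As $q$ is alternating, it follows that $\partial_yq=-Q(q,q)$. Hence $(\partial_x+\partial_y)q=0$. Thus $q=r(x-y)$ for a formal series $r(z)=\Omega/z+\sum_{d\ge0}r_dz^d$, which satisfies
\begin{equation}
r'=Q(r,r).
\label{eq:ric}
\end{equation}

Comparing coefficients gives $d\,r_d-2Q(\Omega,r_d)=\sum_{i+j=d-1}Q(r_i,r_j)$. Fix a norm. There are constants $c>0$ and $d_0\geq 1$, independent of $r_0$, such that
$$\|r_d\|\le\frac cd\sum_{i+j=d-1}\|r_i\|\,\|r_j\|,\quad\forall d\ge d_0.$$
Choose $K$ such that
\begin{equation}
\|r_d\|\le K^{d+1}/c
\label{eq:bound}
\end{equation}
for $d<d_0$. By induction this bound holds for all $d$. So the series converges near $0$.
\end{proof}

\begin{remark}\label{rk:norm}
Let $r(z)$ be any spectral solution, and put $h=\br(r_0)$. Eq.~(\ref{eq:ode}) gives $r'=Q(r,r)+[h\ot1,r]$. Skew-symmetry then gives $[h\ot1+1\ot h,r(z)]=0$. Hence $(e^{-z\ad h}\ot1)r(z)$ is again a spectral solution. It is normalized by Eq.~(\ref{eq:cas}), and its constant term is congruent to $r_0$ modulo $J^2$.
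\end{remark}

\subsection{The associative Yang-Baxter equation}\label{ss:aybe}

Let $A=M_n(\CC)$ with the trace form, and let $\Pi=\sum E_{ij}\ot E_{ji}$. It is shown in~\cite{BGN1} that the skew-symmetric constant solutions of the associative Yang-Baxter equation in $A$ are the skew-adjoint Rota-Baxter operators of weight zero. With a spectral parameter the statement becomes the following.

\begin{theorem}\label{thm:aybe}
Let $r\in A\ot A$ be skew-symmetric, with operator $\alpha$. The following are equivalent.
\begin{enumerate}
\item There is a linear map $\beta:A\to A$ such that, for all $u,v\in A$,
$$\alpha(u)\alpha(v)-\alpha\big(\alpha(u)v+u\alpha(v)\big)=\beta(uv)+\beta^*(u)v+u\beta^*(v).$$
\item There is an alternating $s\in(A\ot A)[[x,y]]$ with $s(0,0)=r$ such that $q=\Pi/(x-y)+s$ satisfies
$$q_{12}q_{13}+q_{13}q_{23}-q_{23}q_{12}=0.$$
\end{enumerate}
\end{theorem}

\begin{proof}
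We pass from cyclic cochains to Lie algebra cochains as in~\cite{LQ}. Apply Section~\ref{ss:cx} to $\g=A\ot M_4(\CC)=\mathfrak{gl}_{4n}$ with the trace form. Then $\Omega=\Pi\ot\Pi'$, where $\Pi'$ is the flip of $\CC^4\ot\CC^4$.

By Schur-Weyl duality, a $GL_4$-invariant element of $C^p$, $p\le4$, is uniquely a sum $\sum_\sigma f_\sigma\ot\sigma$ over the permutations $\sigma$ of $p$ letters. Call it {\bf cyclic} if only $p$-cycles occur. The operator $\delta$ multiplies $\sigma$ by transpositions that involve a new letter. Hence it commutes with the projection onto the cyclic part.

For alternating $q$, the tensor $\CYB(q\ot\Pi')$ is cyclic. Its coefficient at $\Pi'_{12}\Pi'_{13}$ is $q_{12}q_{13}+q_{13}q_{23}-q_{23}q_{12}$, and this determines the other coefficient by alternation. So (ii) says that Eq.~(\ref{eq:step}) has cyclic solutions $s_d$ with $s_0=r\ot\Pi'$.

Now evaluate Eqs.~(\ref{eq:cyb}) and (\ref{eq:psi}), for the operators $\alpha\ot\mathrm{id}$ and $\beta\ot\mathrm{id}$, at $(u\ot E_{12},v\ot E_{23},w\ot E_{31})$. The values are $\sum_{\rm cyc}\tr(\alpha(u)\alpha(v)w)$ and $\sum_{\rm cyc}\tr(\beta(uv)w)$. Thus (i) says that Eq.~(\ref{eq:step}) has a cyclic solution for $d=0$.

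By the induction in Proposition~\ref{pp:formal}, it remains to show that a cyclic cocycle $\Phi\in C^3_d$, $d\ge1$, is the coboundary of a cyclic element. We have $\fn=t\,\mathfrak{sl}_{4n}[t]\oplus t\CC[t]$. By the K\"unneth formula and Lemma~\ref{le:coh}(i),
$$\Phi=\delta s+\sum_k(1\cdot x^k)\wedge\Psi_k$$
for some $s,\Psi_k\in C^2$. By averaging we may take $s$ and the $\Psi_k$ to be $GL_4$-invariant. Every permutation occurring in the last sum has a fixed point. So $\Phi$ is the coboundary of the cyclic part of $s$.
\end{proof}

\section{Poisson structures on Hermitian symmetric spaces}\label{sec:herm}

We study the maps $\pi_p$ in Section~\ref{ss:poly} and prove Theorem~\ref{thm:B}(i) in Section~\ref{ss:class}. The elliptic structures are examined in Section~\ref{ss:ell}.

\subsection{Polyvector fields}\label{ss:poly}

Let $X=G/P$, where the Lie algebra $\fp$ of $P$ contains the positive Borel subalgebra. Let $\fu$ be the nilradical of $\fp$ and $L$ a Levi subgroup. Call a simple root {\bf marked} if it is not a root of $L$.

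The cotangent space of $X$ at $gP$ is $\Ad(g)\fu$, and the value of $\pi(\Phi)$ there is the restriction of the form $\Phi$ to this subspace. Hence $\ker\pi_p$ is the orthogonal complement of the $G$-module generated by $\Lambda^p\fu$. The Schouten square of $\pi(r)$ is a fixed nonzero multiple of $\pi(\CYB(r))$. Therefore
\begin{equation}
\pi(r)\in\Pois(X)\iff\CYB(r)\in\ker\pi_3.
\label{eq:pois}
\end{equation}

\begin{lemma}\label{le:poly}
\begin{enumerate}
\item If $\fu$ contains $e_\varphi$ for every positive root $\varphi$ of height at least $\mathrm{ht}(\theta)-2$, then $\ker\pi_p\subseteq J^p$ for $p=2,3$.
\item If $\fu$ is abelian, then $\pi_p$ is surjective and $J^p\subseteq\ker\pi_p$ for $p=2,3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{le:coh}(ii), the module generated by $\Lambda^p\fu$ contains $(J^p)^\perp$. Take orthogonal complements.

(ii) This is known (see~\cite{BS}), and we include the short proof. The forms in $J^2$ and $J^3$ vanish on every abelian subalgebra, by their description in Section~\ref{ss:op}.

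Let $V$ be an irreducible $G$-module. By Frobenius reciprocity,
$$\Hom_G(V^*,H^0(X,\Lambda^pT_X))=\Hom_P(\Lambda^p\fu,V).$$
So for surjectivity we must extend each $P$-map $f:\Lambda^p\fu\to V$ to a $G$-map $\Lambda^p\g\to V$. As $\fu$ is abelian, $\Lambda^p\fu$ is an $L$-submodule of the space of invariants $(\Lambda^p\g)^{\fu}$, and $f$ takes values in $V^{\fu}$. Extend $f$ to an $L$-map $(\Lambda^p\g)^{\fu}\to V^{\fu}$. By highest weight theory, restriction is an isomorphism $\Hom_G(M,V)\cong\Hom_L(M^{\fu},V^{\fu})$ for every finite-dimensional $G$-module $M$. This gives the required extension.
\end{proof}

\subsection{The classification}\label{ss:class}

\begin{proof}[Proof of Theorem~\ref{thm:B}(i)]
For each listed variety, $\fu$ is abelian and there is one marked root. In the extended Dynkin diagram, its distance from the affine node is $\min(m,n-m)$, $n$, $n-2$, $4$ or $6$, in the order of the list. So this distance is at least three.

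Let $\varphi$ be a positive root of height at least $\mathrm{ht}(\theta)-2$. Then $\theta-\varphi$ is a sum of at most two simple roots. Adding the affine simple root gives an affine root, whose support is connected. Hence the marked root does not occur in $\theta-\varphi$, and $e_\varphi\in\fu$.

By Lemma~\ref{le:poly}, $\pi_2$ is surjective with kernel $J^2$, and $\ker\pi_3=J^3$. So each bivector field on $X$ is $\pi(r_0)$ for a unique normalized $r_0$. By Eq.~(\ref{eq:pois}) and Proposition~\ref{pp:op}, it is Poisson exactly when $r_0$ is relaxed. Now apply Theorem~\ref{thm:A}.
\end{proof}

We recall the classification of spectral solutions. Two of them are {\bf equivalent} if $\tilde r(x-y)=(\phi(x)\ot\phi(y))\,r(x-y)$ for a holomorphic germ $\phi$ with values in $\mathrm{Aut}(\g)$.

\begin{theorem}[Belavin and Drinfeld \cite{BD1}]\label{thm:bd}
A spectral solution extends meromorphically to $\CC$, and its poles form a discrete subgroup $\Gamma$.
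\begin{enumerate}
\item If $\Gamma$ has rank two, then $\g=\mathfrak{sl}_n$ and the solution is equivalent to one of Belavin's elliptic solutions, given in Eq.~$(\ref{eq:bel})$ below.
\item If $\Gamma$ has rank one, the solution is equivalent to a trigonometric one. Up to rescaling, these are given explicitly by a diagram automorphism of $\g$, an admissible triple in the associated affine Dynkin diagram, and a solution of a system of linear equations.
\item If $\Gamma=0$, the solution is equivalent to a rational one.
\end{enumerate}
\end{theorem}

We call a Poisson structure {\bf elliptic}, {\bf trigonometric} or {\bf rational} according to the type of its normalized spectral solution.

\begin{coro}\label{co:tri}
\begin{enumerate}
\item Let $X$ be as in Theorem~\ref{thm:B}(i). The Poisson structures on $X$ are exactly the bivector fields $\pi((\phi\ot\phi)r_0)$, where $\phi\in\mathrm{Aut}(\g)$ and $r_0$ is the constant term of an elliptic, trigonometric or rational solution. Elliptic structures occur only on the Grassmannians $\Gr(m,n)$.
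\item The varieties $\Pois(\Gr(m,n))$, $3\le m\le n-3$, are isomorphic, equivariantly for $SL_n$.
\end{enumerate}
\end{coro}

\begin{proof}
The constant term of every spectral solution is relaxed, so it gives a Poisson structure. For equivalent solutions, setting $y=0$ shows that $\tilde r_0\equiv(\phi(0)\ot\phi(0))r_0$ modulo $J^2$. So (i) follows from Theorems~\ref{thm:B}(i) and~\ref{thm:bd}. In (ii), each variety is linearly isomorphic to the variety of normalized relaxed $\calo$-operators on $\mathfrak{sl}_n$.
\end{proof}

\subsection{The elliptic components}\label{ss:ell}

Let $\Gamma$ be a lattice with positively oriented basis $\omega_1,\omega_2$, and let $\varepsilon$ be a primitive $n$-th root of unity. Let $U,V\in GL_n$ satisfy $UV=\varepsilon VU$. For $0\ne(a,b)\in(\mathbb Z/n)^2$, let $f_{ab}$ be the meromorphic function whose only poles are simple poles on $\Gamma$, with residue $1$ at $0$, such that
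$$f_{ab}(z+\omega_1)=\varepsilon^bf_{ab}(z),\qquad f_{ab}(z+\omega_2)=\varepsilon^{-a}f_{ab}(z).$$
Belavin's solution is
\begin{equation}
r(z)=\frac1{2n^2}\sum_{(a,b)\ne0}f_{ab}(z)\;U^aV^b\ot(U^aV^b)^{-1}.
\label{eq:bel}
\end{equation}
It is normalized. The constant terms of the $f_{ab}$ are Eisenstein series of weight one and level $n$. Let $\mathcal E_\varepsilon$ be the set of Poisson structures obtained from these solutions for a fixed $\varepsilon$.

\begin{theorem}\label{thm:ell}
Let $3\le m\le n-3$. The closures of the sets $\mathcal E_\varepsilon$ are distinct irreducible components of $\Pois(\Gr(m,n))$, each of dimension $n^2+1$. No member of $\mathcal E_\varepsilon$ is induced by a solution of the GCYBE.
\end{theorem}

\begin{proof}
The solutions~(\ref{eq:bel}) are permuted by $\mathrm{Aut}(\g)$. So, by the proof of Corollary~\ref{co:tri}, the union $\mathcal E$ of the sets $\mathcal E_\varepsilon$ is the set of all elliptic structures.

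A solution~(\ref{eq:bel}) determines $\Gamma$. Given an oriented basis, its residues at $\omega_1,\omega_2$ determine $\Ad U$ and $\Ad V$, and hence $\varepsilon$, which does not depend on that basis. So the sets $\mathcal E_\varepsilon$ are disjoint. For fixed $\varepsilon$, the pairs $(\Ad U,\Ad V)$ form one $PGL_n$-orbit, with finite stabilizer. Lattices with an oriented basis taken modulo $n$ form an irreducible algebraic surface, on which the Eisenstein series are regular. Thus $\mathcal E_\varepsilon$ is the image of an irreducible variety of dimension $n^2+1$ under a morphism with finite fibres.

For the first claim it now suffices to show that $\mathcal E$ is open in the classical topology, since an open constructible set is Zariski open. Let $r^{(j)}(z)$ be normalized solutions whose constant terms converge to that of an elliptic solution $r(z)$ with lattice $\Gamma$. By Proposition~\ref{pp:formal} all coefficients converge, and one constant $K$ in Eq.~(\ref{eq:bound}) serves for all $j$. So $r^{(j)}\to r$ on a punctured neighbourhood of $0$.

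By Eq.~(\ref{eq:ric}) and continuous dependence on initial values, the convergence is uniform along every path in $\CC\setminus\Gamma$. In particular it is uniform on small circles around $\omega_1$ and $\omega_2$. The integral of $r$ over each circle is nonzero, so $r^{(j)}$ has a pole inside each circle for large $j$. Its group of poles then has rank two. Hence $\mathcal E$ is open.

Finally let $r$ solve the GCYBE. Then either $r+\Omega/z$, or $r+c\,\Omega\coth(cz)$ for a suitable $c$, is a spectral solution with constant term $r$. The normalization of Remark~\ref{rk:norm} preserves the poles and the Poisson structure. So $\pi(r)$ is not elliptic.
\end{proof}

\section{Poisson structures on flag varieties and the GCYBE}\label{sec:flag}

We prove Theorem~\ref{thm:B}(ii), first for Picard rank at least three and then for two-step flags. The Picard rank of $X=G/P$ is the number of marked roots.

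\subsection{Picard rank at least three}

Let $\calp$ be the homogeneous vector bundle with fibre $\fp$. Arguments similar to the next two lemmas are used for $G/B$ in~\cite{VX}.

We recall Bott's theorem~\cite{Bo}, writing $\rho$ for the half sum of the positive roots. Consider the bundle attached to an irreducible $P$-module of lowest weight $-\mu$. Its $q$-th cohomology vanishes unless
\begin{equation}
\mu=\sigma(\lambda+\rho)-\rho
\label{eq:bott}
\end{equation}
with $\lambda$ dominant and $\sigma$ a Weyl group element of length $q$. In that case it is the dual of the irreducible $G$-module of highest weight $\lambda$. Filtering $\Sym^k\fp$ by irreducible $P$-modules, we see that every constituent of $H^q(X,\Sym^k\calp)$ arises in this way, with $-\mu$ a weight of $\Sym^k\fp$.

\begin{lemma}\label{le:bott}
Suppose that Eq.~$(\ref{eq:bott})$ holds with $\lambda\ne0$ and with $-\mu$ a weight of $\Sym^k\fp$. Then the reflection in each marked root occurs in every reduced word for $\sigma$. In particular, $G$ acts trivially on $H^q(X,\Sym^k\calp)$ if $q$ is less than the Picard rank.
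\end{lemma}

\begin{proof}
Expand weights in simple roots. The coefficient of a marked root in $\mu$ is at most zero. Its coefficient in $\lambda$ is positive, because $\g$ is simple and $\lambda$ is dominant and nonzero. But $\lambda-\mu$ involves only those simple roots that occur in a reduced word for $\sigma$.
\end{proof}

For $p\ge1$, zero is not a weight of $\Lambda^p(\g/\fp)$. Hence
\begin{equation}
H^0(X,\Lambda^pT_X)^G=0.
\label{eq:noinv}
\end{equation}
In particular $(\Lambda^3\g)^G\subseteq\ker\pi_3$, so every solution of the GCYBE gives a Poisson structure.

\begin{lemma}\label{le:kos}
Suppose that the Picard rank is at least two. Then $\pi_2$ is injective, and there are embeddings of $G$-modules
$$\operatorname{coker}\pi_2\hookrightarrow H^2(X,\Sym^2\calp),\qquad\ker\pi_3\hookrightarrow H^2(X,\Sym^3\calp).$$
\end{lemma}

\begin{proof}
Consider the sequence $0\to\calp\to\g\ot\calo_X\to T_X\to0$. Since $H^1(\calo_X)=0$, it shows that $H^0(\calp)$ is a submodule of $\g$ and that $H^1(\calp)$ is a quotient of $H^0(T_X)$. Both are trivial modules by Lemma~\ref{le:bott}. Hence both vanish, the second by Eq.~(\ref{eq:noinv}).

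Let $\mathcal K_p$ be the kernel of $\Lambda^p\g\ot\calo_X\to\Lambda^pT_X$. Then $\ker\pi_p=H^0(\mathcal K_p)$ and $\operatorname{coker}\pi_p=H^1(\mathcal K_p)$. We have the exact Koszul sequences
\begin{gather*}
0\to\Sym^2\calp\to\calp\ot\g\to\mathcal K_2\to0,\\
0\to\Sym^3\calp\to\Sym^2\calp\ot\g\to\calp\ot\Lambda^2\g\to\mathcal K_3\to0.
\end{gather*}
The first sequence gives the first embedding. It also gives $\ker\pi_2=H^1(\Sym^2\calp)$. This module is trivial by Lemma~\ref{le:bott}, and $(\Lambda^2\g)^G=0$, so it vanishes. Since $H^0(\calp)=0$ and $H^1(\Sym^2\calp)=0$, the two connecting maps of the second sequence are injective. Their composite is the second embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(ii) for Picard rank at least three]
By Lemmas~\ref{le:bott} and~\ref{le:kos}, $G$ acts trivially on $\operatorname{coker}\pi_2$ and on $\ker\pi_3$. By Eq.~(\ref{eq:noinv}), it follows that $\pi_2$ is bijective and $\ker\pi_3=(\Lambda^3\g)^G$. Now apply Eq.~(\ref{eq:pois}).
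\end{proof}

\subsection{Two-step flag varieties}

Let $\g=\mathfrak{sl}_n$, and let $X$ parametrize the flags with $\dim V_1=i<\dim V_2=j$. Assume that the block sizes $i$, $j-i$ and $n-j$ are at most $n-3$. Equivalently, at least two of them exceed $1$. In particular $n\ge5$.

\begin{lemma}\label{le:surj}
The map $\pi_2$ is bijective.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:kos} and Eq.~(\ref{eq:noinv}), it suffices to show that $G$ acts trivially on $H^2(\Sym^2\calp)$. Suppose not. Then Eq.~(\ref{eq:bott}) holds with $\lambda\ne0$ and with $\mu$ a sum of at most two roots. By Lemma~\ref{le:bott}, $\sigma$ is a product of the $i$-th and $j$-th simple reflections. Write weights as integer vectors with sum zero. Then $\sum|\mu_k|\le4$ and $\lambda_1>0>\lambda_n$.

Suppose that $j>i+1$. Then $\mu$ is obtained from $\lambda$ by replacing $(\lambda_k,\lambda_{k+1})$ with $(\lambda_{k+1}-1,\lambda_k+1)$ for $k=i,j$. Each new pair contributes at least $2$ to $\sum|\mu_k|$, so all other entries vanish. This forces $i=1$ and $j=n-1$, which is excluded.

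Suppose that $j=i+1$, so that $2\le i\le n-3$. The entries $(a,b,c)=(\lambda_i,\lambda_{i+1},\lambda_{i+2})$ are replaced by $(b-1,c-1,a+2)$ or by $(c-2,a+1,b+1)$. These contribute at least $3$, and the unchanged entries $\lambda_1,\lambda_n$ contribute at least $2$. This contradicts $\sum|\mu_k|\le4$.
\end{proof}

\begin{lemma}\label{le:form}
Let $B$ be a bilinear form on $\g$ that vanishes on all simultaneous conjugates of $(E_{12},E_{34})$. Then $B(u,v)=\tr(buv+cvu)$ for some matrices $b,c$.
\end{lemma}

\begin{proof}
Let $W=\CC^n$. The joint kernel of the four contractions on $W^{\ot2}\ot W^{*\ot2}$ is a sum of four pairwise nonisomorphic irreducible modules. They are the traceless parts of the products of $\Sym^2W$ or $\Lambda^2W$ with $\Sym^2W^*$ or $\Lambda^2W^*$. The tensor $E_{12}\ot E_{34}$ has a nonzero component in each, so its conjugates span the kernel. Thus any extension of $B$ to $\mathfrak{gl}_n$ factors through the contractions. Two of these vanish on $\g\ot\g$, and the other two send $u\ot v$ to $uv$ and $vu$.
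\end{proof}

Let $S_p(u_1,\dots,u_p)=\sum_\sigma\mathrm{sgn}(\sigma)\,u_{\sigma(1)}\cdots u_{\sigma(p)}$. For a matrix $a$, let $\Psi_a\in\Lambda^3\g$ be the form $\tr(aS_3(u,v,w))$. It is invariant when $a$ is a scalar.

\begin{lemma}\label{le:ker}
Every element of $\ker\pi_3$ equals $\Psi_a$ for some matrix $a$.
\end{lemma}

\begin{proof}
Every $E_{kl}$ with $l-k\ge n-3$ lies in $\fu$, because no block has size $n-2$ or more. By Lemma~\ref{le:poly}(i), an element of $\ker\pi_3$ is a form $\psi_\beta$.

Choose indices $k_1,k_2,k_3$ in the first, second and third block. Choose two further indices $l_1<l_2$ in different blocks. The matrices $E_{k_1k_2}$, $E_{k_2k_3}$, $E_{l_1l_2}$ lie in $\fu$, and the value of $\psi_\beta$ on them is $(\beta E_{k_1k_3},E_{l_1l_2})$. This value is zero, and the same holds for all conjugates of the triple. By Lemma~\ref{le:form}, $(\beta u,v)=\tr(buv+cvu)$. Then $\psi_\beta=\Psi_{b+c}$.
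\end{proof}

\begin{prop}\label{pp:scalar}
If $r\in\Lambda^2\g$ and $\CYB(r)=\Psi_a$, then $a$ is a scalar.
\end{prop}

\begin{proof}
Suppose that $a$ is not a scalar, and put $M(u)=[\alpha u,a]$. We first show that $M=0$. The identity $\{r,\CYB(r)\}=0$ of Lemma~\ref{le:bianchi} reads
\begin{equation}
\sum_{k=0}^3(-1)^k\tr\big(M(u_k)\,S_3(u_0,\dots,\widehat{u_k},\dots,u_3)\big)=0.
\label{eq:bi}
\end{equation}
The substitutions below may be made in any basis of $\CC^n$.

Substituting $(E_{25},E_{12},E_{23},E_{34})$ gives $\tr(M(E_{25})E_{14})=0$. By Lemma~\ref{le:form}, and since $M(u)$ is traceless, there are matrices $b,c$ with
$$M(u)=bu+uc+\ell(u)1,\qquad \ell(u)=-\tfrac1n\tr((b+c)u).$$
Now Eq.~(\ref{eq:bi}) becomes
$$\tr\big((b-c)S_4(u_0,\dots,u_3)\big)+\sum_{k=0}^3(-1)^k\ell(u_k)\tr S_3(u_0,\dots,\widehat{u_k},\dots,u_3)=0.$$
Substituting $(E_{12},E_{23},E_{34},E_{45})$ gives $\tr((b-c)E_{15})=0$, so $b-c$ is a scalar. Substituting $(E_{45},E_{12},E_{23},E_{31})$ gives $\ell(E_{45})=0$, so $b+c$ is a scalar and $\ell=0$. Hence $M$ is a scalar operator. But $\tr(M(u)a)=0$ for all $u\in\g$, and $a$ is not a scalar. So $M=0$.

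It follows that $r\in\Lambda^2\mathfrak z$, where $\mathfrak z$ is the centralizer of $a$ in $\g$. Hence $\Psi_a=\CYB(r)$ lies in $\Lambda^3\mathfrak z$. Fix $w\in\mathfrak z^\perp=[a,\g]$ and put $w'=aw+wa$. For all $u,v\in\g$ we have
$$0=\Psi_a(u,v,w)=\tr(uF(v)),\qquad F(v)=vw'-w'v+avw-wva.$$
So $F(v)$ is a scalar for $v\in\g$. If moreover $v$ has rank one, then $F(v)$ has rank at most $4<n$, and so it is zero. Such $v$ span $\g$. Hence on $\mathfrak{gl}_n$ we have $F(v)=\tr(v)f$ for some matrix $f$.

Identify the operator $v\mapsto pvq$ with the tensor $p\ot q$. The operator $v\mapsto\tr(v)f$ becomes $\sum fE_{kl}\ot E_{lk}$, which has rank $n\cdot\operatorname{rank}f$. The operator $F$ becomes
$$1\ot w'-w'\ot1+a\ot w-w\ot a,$$
which has rank at most $4$. So $f=0$ and this tensor vanishes. Reducing both factors modulo scalars, we get $w\in\CC1+\CC a$. This holds for every $w\in[a,\g]$, which contradicts $\dim[a,\g]\ge2n-2$.
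\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(ii) for two-step flags]
By Lemma~\ref{le:surj}, each bivector field on $X$ is $\pi(r)$ for a unique $r\in\Lambda^2\g$. If it is Poisson, then $\CYB(r)$ is invariant, by Eq.~(\ref{eq:pois}), Lemma~\ref{le:ker} and Proposition~\ref{pp:scalar}. The converse was noted after Eq.~(\ref{eq:noinv}).
\end{proof}

\end{document}
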